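\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Corollary B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\bbC{\mathbb{C}}\def\bbR{\mathbb{R}}\def\bbZ{\mathbb{Z}}\def\bbQ{\mathbb{Q}}
\def\cO{\mathcal{O}}\def\cH{\mathcal{H}}\def\cT{\mathcal{T}}
\def\cA{\mathcal{A}}\def\cB{\mathcal{B}}\def\cM{\mathcal{M}}\def\cN{\mathcal{N}}
\def\bq{\mathbf{q}}\def\sfm{\mathsf{m}}\def\sfs{\mathsf{s}}
\def\GL{\operatorname{GL}}\def\GU{\operatorname{GU}}\def\Sp{\operatorname{Sp}}
\def\SO{\operatorname{SO}}\def\rO{\operatorname{O}}
\def\Hom{\operatorname{Hom}}\def\RHom{\operatorname{RHom}}\def\End{\operatorname{End}}
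\def\Tr{\operatorname{Tr}}\def\Ind{\operatorname{Ind}}\def\Res{\operatorname{Res}}
\def\Ad{\operatorname{Ad}}\def\Br{\operatorname{Br}}

\begin{document}

\title[Derived equivalences for finite classical groups]{Derived equivalences between blocks of finite classical groups: arbitrary defect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\ell\nmid q$ be an odd prime. We prove that every unipotent $\ell$-block of $\GU_n(q)$, $\Sp_{2n}(q)$, $\SO_{2n+1}(q)$ or, for $q$ odd, $\rO^\pm_{2n}(q)$ is derived equivalent to a block of a finite general linear group. The defect groups need not be abelian, and $\ell$ may be linear or unitary. Three integers form a complete derived invariant for these blocks in positive defect. The proof constructs tilting complexes by Deligne--Lusztig induction of Gelfand--Graev modules and compares their endomorphism algebras by $\ell$-adic approximation.
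\end{abstract}

\maketitle

\section*{Introduction}

\subsection{Overview}
Let $G$ be a finite classical group over $\mathbb F_q$ and let $\ell\nmid q$ be an odd prime. A basic problem is to sort the $\ell$-blocks of these groups into derived equivalence classes. For the groups $\GL_n(q)$, Chuang and Rouquier \cite{CR} proved that unipotent blocks of equal weight are derived equivalent, whatever their defect groups. Brou\'e's abelian defect group conjecture for $\GL_n(q)$ was a consequence.

Their tool, a categorical Kac--Moody action, was extended to other classical groups by Dudas--Varagnolo--Vasserot \cite{DVV}, Li--Liu--Zhang \cite{LLZ} and Li--Shan--Zhang \cite{LSZ}. With the work of Livesey \cite{Li}, it leads to Brou\'e's conjecture at linear primes. This method has two limits. It never leaves a given tower of groups, and at unitary primes the affine Weyl group need not act transitively on the blocks of a given weight. The local structure suggests that much more is true. For example, Broto, M\o ller and Oliver \cite{BMO} showed that $\Sp_{2n}(q)$ and $\GL_{2n}(q)$ have the same $\ell$-fusion system when $q$ has even order modulo $\ell$.

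In this paper we remove both limits and obtain the derived classification of the unipotent blocks.

\subsection{Derived equivalences}
Throughout, $K$ is a sufficiently large finite extension of $\bbQ_\ell$ and $\cO$ is its ring of integers. Let $G_n$ be one of the following families. For $\rO^\pm_{2n}(q)$ we assume that $q$ is odd, and we treat the two signs together.
\[
\begin{array}{ccccc}
\hline
G_n&\text{type}&\bq&d_0&\xi\\ \hline
\GL_n(q)&A&q&d&\bq^d\\
\GU_n(q)&A&-q&d&\bq^d\\
\Sp_{2n}(q),\ \SO_{2n+1}(q)&B&\pm q&d/2&-\bq^{d/2}\\
\rO^\pm_{2n}(q)&D&\pm q&d/2&-\bq^{d/2}\\ \hline
\end{array}
\]
In types $B$ and $D$ we take $\bq=q$ if $q$ has even order modulo $\ell$, and $\bq=-q$ otherwise. In all types $d$ is the order of $\bq$ modulo $\ell$, and $\ell^a$ is the $\ell$-part of $\bq^d-1$. A block is \emph{unipotent} if it contains a unipotent character. Its defect groups have order $\ell^{aw}(w!)_\ell$ for a unique integer $w$, its \emph{weight}; this will also follow from our proofs.

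\begin{thmA}
Let $b$ and $b'$ be unipotent $\ell$-blocks of groups in the table, possibly of different families and over different fields. If they have the same invariants $(d,a,w)$, then they are derived equivalent over $\cO$. The converse holds for blocks of positive defect.
\end{thmA}

\begin{thmB}
Let $q'$ be a prime power of order $d$ modulo $\ell$ with $(q'^d-1)_\ell=\ell^a$. Every unipotent block with invariants $(d,a,w)$ is derived equivalent to the principal block of $\GL_{dw}(q')$. In particular, if $q$ has even order modulo $\ell$, the principal blocks of $\Sp_{2n}(q)$ and $\GL_{2n}(q)$ are derived equivalent.
\end{thmB}

For $w<\ell$ the defect groups are abelian. Corollary B and \cite{CR} then give an equivalence with the group algebra of $(C_{\ell^a}\rtimes C_d)\wr S_w$, as Brou\'e's conjecture predicts. The main content of Theorem A is the case $w\geq\ell$, which lies outside that conjecture. We do not treat $\ell=2$ or non-unipotent blocks, and we do not show that our equivalences are splendid.

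\subsection{Tilting complexes}
Let $\lambda$ be a unipotent character of $G_m$ of $\ell$-defect zero and let $n=m+wd_0$. For a partition $\mu$ of $w$ we define a perfect complex $\Pi_\mu\lambda$ of $\cO G_n$-modules. It is a Deligne--Lusztig induction, from the Levi subgroup $\prod_i\GL_{\mu_i}(\xi)\times G_m$, of the product of a Gelfand--Graev module with $\lambda$. As usual, $\GL_k(-Q)$ means $\GU_k(Q)$.

\begin{thmC}
The complex $\bigoplus_{\mu\vdash w}\Pi_\mu\lambda$ is a tilting complex for a unipotent block of $G_n$ of weight $w$. Every unipotent block arises from exactly one pair $(w,\lambda)$.
\end{thmC}

For $w\geq\ell$ the summand induced from $\GL_1(\xi)^w\times G_m$ does not generate the block, even over $K$, so all the Gelfand--Graev modules have to be used together. We describe the endomorphism algebra by points which move, merge and split in $\bbC^\times$. It depends on the group only through a root of unity and $d+1$ Hecke parameters. We then show that these parameters can be approximated $\ell$-adically by those of blocks of general linear groups. Since orders in semisimple algebras are rigid, a good approximation gives an isomorphism.

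We rely on the description of unipotent blocks as categorical traces, due to Eteve, Zhu and Gaitsgory--Rozenblyum--Varshavsky, in the form stated in the preprints \cite{E1,E2}. The use of roots of the full twist and of their centralizers goes back to Brou\'e--Michel \cite{BM} and Digne--Michel \cite{DM}. The earlier work closest to our Section \ref{s:mackey} is that of Eteve \cite{E3} on the disjointness of the cohomology groups of the corresponding varieties. The restriction formula in Lemma \ref{l:gg} is a form of a theorem of Dudas \cite{Du}. The dependence of unipotent blocks on $q$ is discussed in \cite[\S6.1]{R2} and \cite{E1}.

\subsection{Organization of the paper}
Section \ref{s:pre} recalls Hecke categories and their traces. Section \ref{s:mackey} proves the Mackey formula that we need, and Section \ref{s:tilt} constructs the tilting complexes. In Section \ref{s:end} we determine their endomorphisms over $K$. In Section \ref{s:comp} we compare the integral structures and prove the main theorems.

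\section{Preliminaries}\label{s:pre}

In this section we fix notation and state the results on Hecke categories that we use.

\subsection{Hecke categories}
Let $R=\cO[[x_1-1,\dots,x_n-1]]=\cO[[y_1,\dots,y_n]]$, where $y_i=x_i-x_i^{-1}$. For $c\in\bbZ$ prime to $\ell$, let $\psi_c$ be the automorphism $x_i\mapsto x_i^c$. Let $(W,S)$ be the group of permutations (type $A$) or of signed permutations (types $B$, $D$) of the $y_i$, or a standard parabolic subgroup of it. It also acts on $V=\bbR^n$. Roots are regarded both as linear forms on $V$ and as elements of $R$.

Let $R_x$ be the bimodule $R$ twisted by $x\in W$. The category of Soergel bimodules is generated by the $B_s=R\otimes_{R^s}R$ under sums, summands and tensor products. In type $D$ we replace $B_{s_0}$ by $R_{s_0}$, where $s_0\in S$ is the sign change. Let $\cH$ be the ind-completion of its bounded homotopy category, viewed as a stable $\infty$-category. We write $AB$ for $A\otimes_RB$, $\cH_I$ for the category attached to $I\subset S$, and $\langle\ \rangle$ for the localizing subcategory generated.

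Put $\nabla_s=(R\to B_s)$ and $\Delta_s=(B_s\to R)$ with $B_s$ in degree $0$. In type $D$ put $\nabla_{s_0}=\Delta_{s_0}=R_{s_0}$. Products along a reduced word of $x$ are denoted by $\nabla_x$ and $\Delta_x$. The following facts are standard \cite{R1,LW,BeR}.
\begin{itemize}
\item[(H1)] The $\nabla_s$ have inverses $\Delta_s$ and satisfy the braid relations. So a braid $\beta$ with image $x\in W$ gives an invertible complex $\Theta_\beta$, whose only cohomology is $H^0=R_x$.
\item[(H2)] There are maps $\Delta_x\to\nabla_x\to\Delta_x$ inducing $\delta_x$ and $1$ on $H^0$. Here $\delta_x$ is the product of the inversions of $x$, short roots being omitted in type $D$. For $x=s$ the cone of the first map lies in $\langle R\rangle$.
\item[(H3)] $\RHom(\Delta_x,\nabla_z)$ is zero for $x\ne z$. For $x=z$ it is free of rank one over $R$ on the first map of (H2).
\item[(H4)] Suppose that $\beta$ conjugates $I'$ onto $I$ in the braid group. Then conjugation $\Ad\Theta_\beta:\cH_{I'}\to\cH_I$ is canonically the twist by $x$.
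\end{itemize}
For (H4), note that $B_s$ is the fibre of any generator of $\Hom(\nabla_s,R[1])$. So the conjugate of a Soergel bimodule is again one, and is identified with its $H^0$. We normalize all isomorphisms between complexes $\Theta_\beta$ to be the identity on $H^0$. Since $\RHom(\Theta_\beta,\Theta_\beta)=R$, they satisfy every coherence condition.

Let $I,J\subset S$ and $D\in W_I\backslash W/W_J$. Let $x$ be the shortest element of $D$ and put $M=I\cap xJx^{-1}$. Every element of $D$ is uniquely $axb$, with $a\in W_I$ shortest in $aW_M$ and $b\in W_J$, and the lengths add. So $\cH_D=\langle\nabla_z:z\in D\rangle$ is an $(\cH_I,\cH_J)$-bimodule. By (H2) and (H3) the $\cH_D$ form a semiorthogonal decomposition. Refine the Bruhat order to a total order. Then the identity of $\cH$ is filtered by bimodule functors $\varpi_{\le D}:\cH\to\cH_{\le D}$, with graded pieces $\varpi_D:\cH\to\cH_D$.

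\begin{lemma}\label{l:bruhat}
Let $p$ be a product of factors $\Delta_s$ or $\nabla_s$ along a reduced word of $x$, whose braid conjugates $x^{-1}Mx$ onto $M$. Then
\[\pi:\cH_I\otimes_{\cH_M}\cH_J\to\cH,\qquad A\otimes B\mapsto ApB\]
has image in $\cH_{\le D}$, and $\varpi_D\pi$ is an equivalence onto $\cH_D$.
\end{lemma}
\begin{proof}
By (H2) the cones of $\Delta_x\to p\to\nabla_x$ lie in $\cH_{<D}$. The source of $\pi$ is generated by the objects $\Delta_a\otimes\Delta_b$, and also by the objects $\nabla_a\otimes\nabla_b$. By (H3), $\RHom(\Delta_a\otimes\Delta_b,\nabla_{a'}\otimes\nabla_{b'})$ is $R$ if $(a,b)=(a',b')$ and zero otherwise. It maps isomorphically onto $\RHom(\Delta_{axb},\nabla_{a'xb'})$, which is the complex of morphisms between the images in $\cH_D$.
\end{proof}

\subsection{Categorical traces}
Let $\cA$ be a compactly generated rigid monoidal category, such as $\cH$, with a monoidal automorphism $F$. Its trace $\Tr(\cA,F)$ is generated by objects $[A]$ for $A\in\cA$, and $[AB]\cong[B\,F(A)]$. We use the following formal properties; see \cite[\S3]{GKRV} and \cite{HSS}.
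\begin{itemize}
\item[(T1)] A compactly generated $(\cA,\cB)$-bimodule $\cM$ with a continuous $F$-semilinear endofunctor $\Phi$ defines a functor $\Tr(\cM,\Phi):\Tr(\cA,F)\to\Tr(\cB,F)$. Tensor products of bimodules go to compositions. A right module gives an object, and $(\cA,\,A\,F(-))$ gives $[A]$.
\item[(T2)] $\Tr(\cM,\Phi)$ is exact in $\Phi$, and is invariant under cyclic permutations of the factors of $\Phi$.
\item[(T3)] A bimodule functor $\pi:\cN\to\cM$ which preserves compact objects, with a map $\pi\Psi\to\Phi\pi$, induces $\Tr(\cN,\Psi)\to\Tr(\cM,\Phi)$. This map is built from the unit and counit of $\pi$ and its right adjoint. It respects composition, so adjoint bimodules give adjoint functors.
\item[(T4)] In particular, a compact $C\in\cA$ and $\phi:CA\to A'F(C)$ give a morphism $(C,\phi):[A]\to[A']$. For $f:C'\to C$ and $\phi:CA\to A'F(C')$ one has $(C,F(f)\phi)=(C',\phi f)$.
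\end{itemize}
If $C$ is invertible, $[A]\mapsto[AC]$ is an equivalence $\Tr(\cA,\Ad(C)F)\to\Tr(\cA,F)$. If $F$ permutes the factors of $\cA^{\otimes k}$ cyclically, then $\Tr(\cA^{\otimes k},F)\simeq\Tr(\cA,F^k)$. All our Frobenius maps have fixed schemes which are finite over $\cO$. Hence the completion of tensor products of power series rings does not affect traces; compare condition (Fin) in \cite{E1}.

\subsection{Unipotent blocks as traces}
\begin{theorem}[{\cite[\S1.1]{E1}, \cite{E2}}]\label{t:trace}
Let $\mathbf G$ be a connected reductive group with connected centre, whose Frobenius acts on the root datum by $q\sigma$. The trace of $\psi_q\sigma$ on its category of complexes of Soergel bimodules is the derived category of the sum of the unipotent blocks of $\cO\mathbf G^F$. The objects $[\Delta_x]$ and $[\nabla_x]$ are the unipotent parts of $R\Gamma_c(Y(x))[l(x)]$ and $R\Gamma(Y(x))[l(x)]$, where $Y(x)$ is the Deligne--Lusztig variety. The ring $R$ acts on them through the finite torus.
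\end{theorem}

\begin{corollary}\label{c:trace}
The category $\cT_n=\Tr(\cH,\psi_\bq)$ is the derived category of the sum of the unipotent blocks of $\cO G_n$.
\end{corollary}
\begin{proof}
As $\ell$ is odd, passing to the adjoint group in types $B$, $C$ and $D$ changes neither $R$ nor the unipotent blocks \cite[Ch.~17]{CE}. In type $D$ our category $\cH$ is the crossed product of the usual one by the graph automorphism. Its trace is therefore the crossed product of the sum of the two traces for $\SO^\pm_{2n}(q)$. The equivalence of Theorem \ref{t:trace} respects pinned automorphisms by transport of structure, so we obtain $\rO^\pm_{2n}(q)$. Finally, if $\bq=-q$, then composing the Frobenius with $\Ad\nabla_{w_0}$ gives $\psi_\bq$ by (H4). In that case we use $[A]\mapsto[A\nabla_{w_0}]$.
\end{proof}

\section{A Mackey formula for periodic induction}\label{s:mackey}

In this section $F=\sigma\psi_\bq$, where $\sigma$ is a signed permutation preserving the positive roots of $W$, and $\cT=\Tr(\cH,F)$. We fix an angle $\vartheta\ge0$ and put $\zeta=e^{i\vartheta}$.

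\subsection{Induction functors}
A point $u=u_1+iu_2\in V_\bbC$ is \emph{generic} if $u$ and $u_1$ have the same stabilizer $W_u$. We represent a generic $W$-orbit by the point whose real part is dominant. Then $W_u$ is a standard parabolic subgroup, with Hecke category $\cH_u\subset\cH$.

Let $\gamma$ be a path with constant stabilizer between generic points of the orbits of $u$ and $u'$. Translating it by a small regular dominant vector gives a braid, and so a complex $\Theta_\gamma$. Our convention is that a wall crossed counterclockwise contributes $\nabla_s$. By (H4), $\Ad\Theta_\gamma$ maps $\cH_{u'}$ onto $\cH_u$.

A generic point $u$ is \emph{periodic} if $\zeta\sigma u\in Wu$. Let $r_u$ be the complex of the clockwise rotation from $\zeta\sigma u$ to $\sigma u$. Then $F_u=\Ad(r_u)F$ preserves $\cH_u$, and $(W_u,F_u)$ is a pair of the same kind as $(W,F)$. Put $\cT_u=\Tr(\cH_u,F_u)$. The bimodules $(\cH,r_uF(-))$ and $(\cH,F(-)r_u^{-1})$ give a functor
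\[\Ind_u:\cT_u\to\cT,\qquad[A]\mapsto[Ar_u],\]
and its right adjoint $\Res_u$.

A \emph{refinement} of $u$ is a point $u^+=u+\epsilon u'$, with $\epsilon>0$ small and $u'$ periodic for $(W_u,F_u)$. We denote the functors attached to $u'$ by $\Ind^u_{u^+}$ and $\Res^u_{u^+}$. Rotating first $u'$ and then $u$ shows that $r_{u^+}=r_{u'}r_u$, so $\Ind_{u^+}=\Ind_u\Ind^u_{u^+}$.

Let $\gamma$ be a path from $u$ to $u'$ with constant stabilizer, along which $\zeta\sigma\gamma\in W\gamma$. Then $r_uF(\Theta_\gamma)\cong\Theta_\gamma r_{u'}$. So $\gamma$ gives an equivalence $\gamma_*:\cT_u\to\cT_{u'}$ and an isomorphism $\tau_\gamma:\Ind_u\to\Ind_{u'}\gamma_*$, called \emph{transport}. It depends only on the homotopy class of $\gamma$ and respects concatenation.

\subsection{Mackey formula}
Let $u,v$ be periodic. We assume that they are \emph{in general position}: no two nonzero numbers $\alpha(u)$ and $\beta(v)$, for roots $\alpha$ and $\beta$, are proportional over $\bbR$. A double coset $D=W_uxW_v$ is the same as the $W$-orbit of the pair $(u,xv)$. Call it \emph{fixed} if this orbit is stable under $\zeta\sigma$. In that case $u^+=u+\epsilon xv$ and $v^+=v+\epsilon x^{-1}u$ are refinements. The straight segment from $xv^+$ to $u^+$ has constant stabilizer. We use it to identify $\cT_{v^+}$ with $\cT_{u^+}$, and write $\tau_D$ for its transport.

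\begin{theorem}\label{t:mackey}
There is an isomorphism
\[\bigoplus_{D\text{ fixed}}\Ind^v_{v^+}\Res^u_{u^+}\longrightarrow\Res_v\Ind_u.\]
Its component at $D$ is adjoint to $\tau_D$ followed by the counit $\Ind_{u^+}\Res^u_{u^+}\to\Ind_u$.
\end{theorem}

\subsection{The proof of the Mackey formula}
By (T1), $\Res_v\Ind_u$ is the trace of $\Phi=r_uF(-)r_v^{-1}$ on $\cH$. Rotate $(\sigma u,\sigma v)$ counterclockwise by $\vartheta$. There are finitely many angles at which one of the two points is not generic, and by general position this never happens for both at once. Hence $\Phi=\Phi_N\cdots\Phi_1F$, with one step for each such angle. The rotation identifies the sets of double cosets before and after each step, although it changes their Bruhat order. The function
\[h(u,v)=\langle u_1,v_2\rangle-\langle u_2,v_1\rangle\]
is invariant under $W$, $\sigma$ and simultaneous rotation. So it is a function of $D$.

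\begin{lemma}\label{l:monotone}
If $\varpi_E\Phi_i\varpi_D\ne0$, then $E=D$ or $h(E)>h(D)$. For a step caused by $v$ we also have $E\le D$ in the order before the step.
\end{lemma}
\begin{proof}
Consider a step caused by $u$, and evaluate all points at the critical angle. Let $W_+$ be the stabilizer of $u_1$, with longest element $w_+$. Then $u_2$ is $W_+$-dominant, and the representative of $u$ after the step is $w_+u$. Up to an invertible object of $\cH_u$, the step is left multiplication by $\Delta_{w_+}$.

Write $z\in D$ as $z'z''$, with $z'\in W_+$ and $z''$ shortest in $W_+z$. By (H2), the object $\Delta_{w_+}\nabla_z=\Delta_{w_+z'}\nabla_{z''}$ lies in the subcategory generated by the $\nabla_{w_+ez''}$ with $z'\le e\in W_+$. So $E$ is the orbit of $(u,ez''v)$ for such an $e$. The first term of $h$ does not depend on $e$. As $u_2$ and $z''v_1$ are $W_+$-dominant, each reflection $s_\alpha$ in a Bruhat chain from $z'$ to $e$ weakly decreases $\langle u_2,ez''v_1\rangle$. If the decrease is zero, then $\alpha$ vanishes on $u_2$ or on the current translate of $v_1$. It then vanishes on $u$ or on that translate of $v$, so $s_\alpha$ does not change the double coset.

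A step caused by $v$ is right multiplication by $\nabla_{w_+}$, where now $W_+$ is the stabilizer of $v_1$. Write $z=z''z'$ with $z'\in W_+$ and $z''$ shortest. We have $\nabla_{z'}\in\langle\Delta_e:e\le z'\rangle$ and $\Delta_e\nabla_{w_+}=\nabla_{ew_+}$. So $E$ is the orbit of $(u,z''ev)$ with $e\le z'$. Now the second term of $h$ is constant, and the first increases in the same way as before.
\end{proof}

Insert the filtration of the identity functor before each step. By (T2), $\Tr(\cH,\Phi)$ acquires a finite filtration indexed by cyclic sequences of double cosets, in lexicographic order. By Lemma \ref{l:monotone} only the constant sequences contribute, and these correspond to the fixed double cosets. The graded piece at $D$ is the trace of $\prod_i(\Phi_i\varpi_D)\,F$.

Fix such a $D$. Let $p_i$ be the complex of the segment from $u^+$ to $xv^+$, rotated up to a time just after step $i$. The real part of a segment crosses each wall at most once. So Lemma \ref{l:bruhat} applies to $p_i$ and gives a functor $\pi_i:\cN_i\to\cH_{\le D}$ such that $\varpi_D\pi_i$ is an equivalence. The rotating segment is a homotopy. It shows that $\Phi_i(p_{i-1})\cong a_ip_ib_i$, where $a_i\in\cH_u$ and $b_i\in\cH_v$ record the rotation of the two refinements about $u$ and $v$. These objects define equivalences $\Psi_i:\cN_{i-1}\to\cN_i$ with $\pi_i\Psi_i\cong\Phi_i\pi_{i-1}$.

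By (T1) the trace of $\Psi_N\cdots\Psi_1F$ is $\Ind^v_{v^+}\Res^u_{u^+}$. The map to $\Tr(\cH,\Phi)$ given by (T3) is the one in the theorem, since $\pi_N$ is the composite of the unit of $\cH_v\subset\cH$, the transport, and the counit for $u^+$. The counit of $\pi_i$ factors through $\varpi_{\le D}$, so this map factors through the step $D$ of the filtration. The induced map to the graded piece is defined by the equivalences $\varpi_D\pi_i$ and the maps
\begin{equation}\label{e:local}
\varpi_D\Phi_i\pi_{i-1}\longrightarrow\varpi_D\Phi_i\varpi_D\pi_{i-1}.
\end{equation}
Theorem \ref{t:mackey} therefore follows from the next lemma.

\begin{lemma}
The maps \eqref{e:local} are isomorphisms.
\end{lemma}
\begin{proof}
Let $x$ be the shortest element of $D$ before the step. We must show that $\varpi_D\Phi_i$ kills the cone of $p_{i-1}\to\nabla_x$. This cone lies in $\cH_{<D}$, so for a step caused by $v$ we apply Lemma \ref{l:monotone}.

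For a step caused by $u$, compute $p_{i-1}$ at an angle very close to the critical one. The segment first crosses walls of $W_+$ and afterwards only other walls. Hence $p_{i-1}=p'p''$ along a factorization $x=x'x''$, where $x'\in W_+$ and $x''$ is shortest in $W_+xW_v$. For a positive root $\alpha$ of $W_+$ with $\alpha(u)\neq0$, the number $\alpha(u)$ lies just to the right of the positive imaginary axis. So all the initial crossings are counterclockwise, and $p'=\nabla_{x'}$. The cone thus lies in $\langle\nabla_z:W_+zW_v<W_+xW_v\rangle$. This subcategory is stable under $\Phi_i$ and is killed by $\varpi_D$.
\end{proof}

\section{Tilting complexes}\label{s:tilt}

In this section we construct the complexes $\Pi_\mu\lambda$, compute the morphisms between them and show that they generate. From now on $F=\psi_\bq$ and $\vartheta=2\pi/d$.

\subsection{Configurations and labellings}
A \emph{configuration} of weight $w$ is a multiset $u$ of size $dw$ in $\bbC^\times$ which is stable under $\mu_d=\langle\zeta\rangle$. Except in the interior of a path, we assume that its distinct points and $0$ have distinct real parts. The multiplicities of its $\mu_d$-orbits form a partition $\mu$ of $w$.

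Let $n=m+wd_0$. We identify $u$ with the periodic point of $V_\bbC$ which has $m$ zero coordinates and whose other coordinates, together with their negatives in types $B$ and $D$, form $u$. Then
\[W_u=W'_u\times W_m,\qquad W'_u=\prod_iS_{\mu_i}^{\,d_0},\qquad\cT_u=\cT'_u\otimes\cT_m.\]
Let $R'$ be the ring in the variables of the nonzero coordinates, and $\cH'_u$ the Hecke category of $(R',W'_u)$. Refinements of configurations are understood to leave the zero coordinates unchanged.

The group $U=1+\ell^a\bbZ_\ell$ is topologically generated by $\xi$, and it acts on the roots of unity of $\ell$-power order. Let $Z_k$ be the quotient of $\cO[[y_1,\dots,y_k]]^{S_k}$ by all $f-\psi_\xi f$. Its $K$-points are the $U$-stable multisets of $k$ such roots. It is finite over $\cO$, because $x_i^{\xi^{k!}}=x_i$ at each of its points. Being a complete intersection, it is flat. It is generically \'etale, because the eigenvalues of the differential of $\psi_\xi^{k!}$ at a fixed point are nontrivial powers of $\xi$. So $Z_k$ is the ring of functions on these multisets generated by the elementary symmetric functions. In particular it depends only on $k$ and $a$.

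Put $Z_u=\bigotimes_iZ_{\mu_i}$. This is the ring of the fixed scheme of $F_u$ on $(R')^{W'_u}$. Its points are the \emph{labellings} $\eta$ of $u$. A labelling gives each point $z$ of multiplicity $k$ a $U$-stable multiset $\eta(z)$ of size $k$, subject to $\eta(\zeta z)=\eta(z)^\omega$. Here $\omega\in\bbZ_\ell$ is a fixed primitive $d$-th root of unity, congruent to $\bq^{\pm1}$.

\subsection{Gelfand--Graev objects}
Soergel bimodules act on $D(R')$ by tensor product, and $F_u$ acts on it semilinearly. Let $\Gamma_u\in\cT'_u$ be the object given by this $\cH'_u$-module.

\begin{lemma}\label{l:gg}
Let $u^+$ denote a refinement of $u$.
\begin{itemize}
\item[$(a)$] $\Gamma_u$ is compact, $\RHom(\Gamma_u,\Gamma_u)=Z_u$, and $\Res^u_{u^+}\Gamma_u=\Gamma_{u^+}$.
\item[$(b)$] $\cT'_u$ is the derived category of a symmetric $\cO$-algebra, and the objects $\Ind^u_{u^+}\Gamma_{u^+}$ generate it.
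\item[$(c)$] Let $\sfm:\Ind^u_{u^+}\Gamma_{u^+}\to\Gamma_u$ be the counit. Then $f\mapsto(g\mapsto\sfm gf)$ is an isomorphism
\[\RHom(\Gamma_u,\Ind^u_{u^+}\Gamma_{u^+})\cong\Hom_{Z_u}(Z_{u^+},Z_u).\]
\end{itemize}
\end{lemma}
\begin{proof}
$(a)$ Put $R''=(R')^{W'_u}$ and $B_u=R'\otimes_{R''}R'$, a Soergel bimodule. The forgetful functor $\cH'_u\to D(R')$ has the right adjoint $R'\otimes_{R''}-$. So $D(R')$ is the category of $B_u$-modules in $\cH'_u$, and its module endofunctors form $D(R'')$. By (T3) we get a fully faithful functor $D(Z_u)\to\cT'_u$ with a continuous right adjoint, which sends $Z_u$ to $\Gamma_u$. By (H1) a complex $\Theta_\beta$ acts on $D(R')$ canonically as its permutation, which gives the formula for $\Res^u_{u^+}$. We note from (T2) that $[B_u]$ is a sum of copies of $\Gamma_u$.

$(b)$ We may assume that $u$ is one orbit of multiplicity $k$. Then $F_u$ permutes the $d_0$ factors $S_k$ cyclically, and $F_u^{d_0}$ acts on one of them as $\Ad(\nabla_{w_0}^j)\psi_\xi$. Here $j=2$ in type $A$ and $j=1$ otherwise. So $\cT'_u\simeq\Tr(\cH(S_k),\psi_\xi)$, and Corollary \ref{c:trace} gives the first claim.

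If $u^+$ splits the orbit according to a partition $\nu$, the $d_0$ factors of $r_{u'}$ multiply to the clockwise rotation by $j\pi$. This is $\Delta_{w_0}^j$ up to a braid of $S_\nu$, which the bimodule $B_\nu$ of the longest element of $S_\nu$ absorbs. Hence the equivalence takes a sum of copies of $\Ind^u_{u^+}\Gamma_{u^+}$ to a sum of copies of $[B_\nu]$.

Let $P$ be an indecomposable compact object. Its multiplicity in $[B]$, for Soergel bimodules $B$, is a trace function on their Grothendieck ring $\bbZ S_k$. The classes $\sum_{x\in S_\nu}x$ of the $B_\nu$ span the cocentre of $\bbQ S_k$. So if $P$ is a summand of some $[B]$, it is a summand of some $[B_\nu]$. This proves generation.

$(c)$ By $(a)$ we have $\RHom(\Ind^u_{u^+}\Gamma_{u^+},\Gamma_u)=\sfm Z_{u^+}$. Now apply Serre duality for perfect complexes over a symmetric algebra.
\end{proof}

\subsection{Morphisms}
We call $\lambda\in\cT_m$ \emph{cuspidal} if it is the indecomposable projective module of a block of defect zero and $\Res_v\lambda=0$ for every periodic $v\ne0$. We identify it with its character. For such $\lambda$, put
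\[\Pi_u\lambda=\Ind_u(\Gamma_u\boxtimes\lambda)\in\cT_n.\]
There are four kinds of morphisms between these objects.
\begin{itemize}
\item The ring $Z_u$ acts on $\Pi_u\lambda$; we call its elements \emph{dots}. Over $K$ they split $\Pi_u\lambda$ into summands $(u,\eta)$ indexed by the labellings.
\item A path $\gamma$ of configurations gives a \emph{transport} $\tau_\gamma$, since $\gamma_*$ preserves $\Gamma$ and is the identity on $\cT_m$. So up to isomorphism $\Pi_u\lambda$ depends only on $\mu$; this is the complex $\Pi_\mu\lambda$.
\item A refinement gives a \emph{merge} $\sfm:\Pi_{u^+}\lambda\to\Pi_u\lambda$.
\item Let $\eta^+$ be a labelling of $u^+$ and $\eta$ the induced labelling of $u$. Lemma \ref{l:gg}$(c)$ gives a unique section $\sfs:(u,\eta)\to(u^+,\eta^+)$ of $\sfm$ coming from $\cT'_u$, the \emph{split}. The integral morphism attached to $\varphi\in\Hom_{Z_u}(Z_{u^+},Z_u)$ is
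\[\sfs_\varphi=\sum_{\eta^+}\varphi(1_{\eta^+})(\eta)\,\sfs.\]
\end{itemize}
Merges are transitive. If a path $\gamma^+$ refines a path $\gamma$, which may be constant, then $\sfm\tau_{\gamma^+}=\tau_\gamma\sfm$. Indeed, the two braids differ by a braid of $W'_u$, which acts on $D(R')$ as its permutation. By uniqueness, splits are also transitive and commute with transport.

\begin{proposition}\label{p:hom}
Let $\lambda,\lambda'$ be cuspidal and let $u,v$ be in general position. If $\lambda\neq\lambda'$, then $\RHom(\Pi_v\lambda',\Pi_u\lambda)=0$. If $\lambda=\lambda'$, this complex is concentrated in degree $0$ and equals
\[\bigoplus_D\ \{\sfm\,\tau_D\,\sfs_\varphi:\varphi\in\Hom_{Z_v}(Z_{v^+},Z_v)\}.\]
Here $D$ runs over the $\mu_d$-invariant matchings between the multisets $u$ and $v$.
\end{proposition}
\begin{proof}
Apply Theorem \ref{t:mackey}. A fixed double coset is an invariant matching in which the zero coordinates also take part. If it matches a zero of $u$ with a nonzero point of $v$, then $\Res^u_{u^+}$ kills $\Gamma_u\boxtimes\lambda$. If it matches a zero of $v$ with a nonzero point of $u$, the term vanishes because $\lambda'$ is orthogonal to induced objects, by Serre duality. Otherwise Lemma \ref{l:gg} computes the term as $\Hom_{Z_v}(Z_{v^+},Z_v)\otimes\RHom(\lambda',\lambda)$.
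\end{proof}

The same proof applies inside $\cT'_o$ to two refinements of a configuration $o$. In this \emph{local form} of the proposition, $D$ matches only points lying near the same point of $o$.

\subsection{Generation}
\begin{lemma}\label{l:defect}
Every block of $\cT_n$ of positive defect lies in the subcategory generated by the images of the functors $\Ind_u$ with $u\ne0$.
\end{lemma}
\begin{proof}
If $d=1$, take $u=(1,\dots,1)$. Assume $d\ge2$. In type $D$ it suffices to treat $\SO^\pm_{2n}(q)$ and induce. So let $b$ be a unipotent block of a group $G=\mathbf G^F$ with $\mathbf G$ connected. Let $(P,e)$ be a maximal $b$-Brauer pair, and let $(g,c)\in(P,e)$ be a Brauer element with $1\ne g\in Z(P)$. As $\ell$ is odd, $\mathbf L=C_{\mathbf G}(g)$ is a Levi subgroup; put $L=\mathbf L^F$.

Let $C=R\Gamma_c(Y)c$, where $Y$ is the Deligne--Lusztig variety of any parabolic subgroup with Levi complement $\mathbf L$. It is perfect on both sides, so its dual $C^*$ is adjoint to it on both sides. The composite
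\[\cO G\to C\otimes^{\mathbb L}_{\cO L}C^*\xrightarrow{\ g\ }C\otimes^{\mathbb L}_{\cO L}C^*\to\cO G\]
is a central element $z$. On an irreducible character $\chi$ it acts by $|G:L|\,({}^*R^G_L\chi)(gc)/\chi(1)$. The idempotent $c$ is supported on $\ell$-regular elements, so the character formula for Lusztig restriction gives $({}^*R^G_L\chi)(gc)=\chi(gc)$; see \cite[Ch.~21]{CE}. Hence $z$ is the relative trace of $gc$ from $L$ to $G$.

Apply the central character of $e$ to $\Br_P(z)$. It vanishes on the $\ell$-sections of elements outside $Z(P)$. So it counts the conjugates of $(g,c)$ which belong to $(P,e)$ and lie in $Z(P)$. These form one orbit of the $\ell'$-group $N_G(P,e)/PC_G(P)$. Thus $z$ is invertible in $b$, and $b\in\langle C\rangle$. The same holds for the dual complex $R\Gamma(Y)$.

The eigenvalues of $g$ form a multiset stable under $\mu_d(\bbZ_\ell)\times U$. The stabilizer of a nontrivial eigenvalue lies in $U$. So we can map the nontrivial eigenvalues equivariantly to one $\mu_d$-orbit in $\bbC^\times$. This gives a periodic point $u\neq0$ whose Levi subgroup contains $\mathbf L$. Since $\vartheta\le\pi$, we have $r_u=\Delta_y$ with $y$ shortest in $W_uy$. The image of $\Ind_u$ thus contains all $[\Delta_{xy}]$ with $x\in W_u$. By Corollary \ref{c:trace} these are the unipotent parts of the $R\Gamma_c(Y(xy))$, or of the $R\Gamma(Y(xyw_0))$ if $\bq=-q$. For a suitable parabolic subgroup they generate $bC$, or its dual version. This follows from transitivity of Deligne--Lusztig induction and from the theorem of Bonnaf\'e--Rouquier \cite[Th.~A]{BR} that the Deligne--Lusztig complexes of tori generate the perfect complexes.
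\end{proof}

\begin{proposition}\label{p:tilt}
The category $\cT_n$ is the product of subcategories $\cT(w,\lambda)$, where $\lambda$ runs over the cuspidal objects of $\cT_{n-wd_0}$ for all $w$. The object $\bigoplus_{\mu\vdash w}\Pi_\mu\lambda$ is a tilting complex for $\cT(w,\lambda)$.
\end{proposition}
\begin{proof}
By Proposition \ref{p:hom} we need only show that all the $\Pi_\mu\lambda$ together generate $\cT_n$. We use induction on $n$. For $u\ne0$ they generate the image of $\Ind_u$, by Lemma \ref{l:gg}$(b)$, the result for $\cT_m$, and transitivity. So they generate the blocks of positive defect. A block of defect zero is either cuspidal or contains a nonzero summand of some $\Pi_\mu\lambda$. Such a summand has torsion-free endomorphism ring, so it generates the block.
\end{proof}

\section{Endomorphism algebras}\label{s:end}

In this section we fix a cuspidal $\lambda$ and determine the relations between transports, merges and splits over $K$.

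\subsection{Local relations}
A labelled configuration is \emph{thin} if each label $\eta(z)$ is a single $U$-orbit. In a thin configuration, let $T$ be the counterclockwise exchange of two neighbouring points. Let $X$ be the rotation by $2\pi/d$ of a point close to the origin.

\begin{lemma}\label{l:rel}
There are $t\in\{\xi,\xi^{-1}\}$ and $Q_j\in\omega^jU$, for $j\in\bbZ/d$, with the following properties.
\begin{itemize}
\item[$(a)$] If the two labels differ, then $T^2=1$.
\item[$(b)$] If they are the same orbit, of size $f$, then $(T-1)(T+t^f)=0$.
\item[$(c)$] If the label is not $\{1\}$, then $X^d=1$.
\item[$(d)$] If the label is $\{1\}$, then $\prod_j(X-Q_j)=0$.
\end{itemize}
\end{lemma}
\begin{proof}
By transitivity we may omit all the other points. For $(a)$ and $(b)$ we work in $\cT'_o$, where $o$ is obtained by merging the two points of $u$.

$(a)$ By the local form of Proposition \ref{p:hom}, $T^2$ is a scalar. It is $1$ because $\sfm T^2=\sfm\ne0$.

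$(b)$ Now the endomorphism algebra has the basis $1,T$. So $T^{-1}=cT+c'$, and $1$ is an eigenvalue since $\sfm T=\sfm$. It remains to show that $c=\xi^{\pm f}$, with a sign that depends only on our conventions.

Let $x$ be the shortest element of the maximal double coset $D$ in $W'_u\backslash W'_o/W'_u$. The two exchanges have the complexes $\nabla_x$ and $\Delta_x$. The rotation of $u$ about $o$ is a product of half twists of the factors of $W'_o$, up to $\cH'_u$. So $\Phi$ preserves $\cH_{<D}$, and we can project to the trace of $\Phi$ on the quotient. The identity morphism projects to zero, and each exchange projects to an isomorphism by Lemma \ref{l:bruhat}. In the quotient the map $\Delta_x\to\nabla_x$ is invertible. By (H2) it intertwines the semilinear structures up to the unit $J=F_u(\delta_x)/\delta_x$. Hence $c^{\pm1}$ is the value of $J$ at our labelling.

Multiplying over the $d_0$ factors, this is the value of
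\[\prod_{i,j=1}^f\frac{\psi_\xi(y_i)-\psi_\xi(y'_j)}{y_i-y'_j}\]
when both $(y_i)$ and $(y'_j)$ run through the given orbit. The factors with $y_i\ne y'_j$ cancel. The others give the derivative of $\psi_\xi^f$ at a fixed point, which is $\xi^f$.

$(c)$ The full rotation has the complex $C=\nabla_y\nabla_{y^{-1}}$, where $y$ is shortest in $W_uw_0$. By (H2) there are maps $\alpha:R\to C$ and $\beta:C\to R$ inducing $\delta=\pm\delta_y\in R^{W_u}$ and $1$ on $H^0$. Let $A$ be a Soergel bimodule for $W_u$. On $[Ar_u]$ the transport $X^{\pm d}$ is a morphism $(C,\phi)$, where $\phi$ is the identity on $H^0$. By (T4),
\[(C,F(\alpha\beta)\phi)=(R,F(\beta)\phi\alpha).\]
The left side is $X^{\pm d}$ composed with $F_u(\delta)$. The right side is $\delta$, because endomorphisms of $Ar_u$ are determined on $H^0$. Now $\delta$ and $F_u(\delta)$ act in the same way on $\cT_u$, and $\Gamma_u\boxtimes\lambda$ is a summand of some $[A]$. Hence $(X^d-1)\delta=0$ on $\Pi_u\lambda$.

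As $\lambda$ is a unipotent character, $R^{W_m}$ acts on it through $x_i=1$. So $\delta$ acts on $(u,\eta)$ by its value at $(\eta,1)$. This value is nonzero, since the orbits $\eta(z)^{\omega^j}$ are pairwise disjoint and do not contain $1$.

$(d)$ We first note that $\lambda$ is rational valued. For the connected groups this is classical. For $\rO^\pm_{2m}(q)$, the function $\mathbb O^+$ of Li--Shan--Zhang separates unipotent characters \cite[Theorem C$(c)$]{LSZ}. It is a quotient of minimal polynomials of an operator defined over $\bbQ$ whose eigenvalues lie in $\pm q^\bbZ$, so it takes the same value on Galois conjugate characters. Being of defect zero, $\lambda$ is therefore defined over $\bbZ_\ell$, and we may work over $\bbZ_\ell$.

Let $u$ have weight one. By Proposition \ref{p:hom}, $\End(\Pi_u\lambda)$ has the basis $1,X,\dots,X^{d-1}$ over $Z_1=\bbZ_\ell[x]/(x^{\ell^a}-1)$. Write $X^d-1=\sum c_jX^j$. By $(c)$ each $c_j$ vanishes at all roots of unity other than $1$, so $c_j(1)\in\ell^a\bbZ_\ell$. Thus on the label $\{1\}$ the operator $X$ satisfies a monic polynomial congruent to $X^d-1$ modulo $\ell^a$. Hensel's lemma concludes the proof.
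\end{proof}

\subsection{Hecke algebras}
Let $(u,\eta)$ be thin. Choose representatives $o$ for the nontrivial $U$-orbits modulo the action of $\omega$, which is free. Let $k_o$ be the number of points labelled $o$, and let $dk_1$ be the number of points labelled $\{1\}$. Put
\[W_\eta=G(d,1,k_1)\times\prod_oS_{k_o}.\]
Let $H_\eta(t,Q)$ be its Hecke algebra over $K$: the tensor product of the Ariki--Koike algebra with parameters $t$ and $Q=(Q_j)$, and of the Hecke algebras of the $S_{k_o}$ with parameters $t^{|o|}$.

\begin{proposition}\label{p:hecke}
\begin{itemize}
\item[$(a)$] If $(u,\eta)$ is thin, transport induces an isomorphism $H_\eta(t,Q)\to\End(u,\eta)$.
\item[$(b)$] If $(u^+,\eta^+)$ is a thin refinement of $(u,\eta)$, then $\sfs\sfm$ is the symmetrizing idempotent $e$ for the exchanges of equally labelled points near each point of $u$.
\end{itemize}
\end{proposition}
\begin{proof}
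$(a)$ In each $\mu_d$-orbit mark a point whose label is a chosen representative or $\{1\}$. The loops which preserve $\eta$ form the fundamental group of
\[\{(z_i):z_i\ne0,\ z_i\notin\mu_dz_j\text{ for }i\neq j\}/W_\eta.\]
By Lemma \ref{l:rel}$(a)$ and $(c)$, transport is trivial around the hyperplanes on which two different labels meet or a nontrivial label meets $0$. So it factors through the braid group of $W_\eta$; see \cite{BMR}. By parts $(b)$ and $(d)$ it factors through $H_\eta(t,Q)$, which has dimension $|W_\eta|$ by \cite{AK}. By Proposition \ref{p:hom}, $\End(u,\eta)$ has a basis of $|W_\eta|$ transports.

$(b)$ By the local form of Proposition \ref{p:hom}, $\sfs\sfm$ is a linear combination of transports along loops which refine the constant path. Composing with $\sfm$ shows that the coefficients have sum $1$. Each of these transports fixes $e$, so $\sfs\sfm e=e$. On the other hand $\sfm e=\sfm$.
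\end{proof}

\subsection{Parameters for general linear groups}
\begin{proposition}\label{p:gl}
Let $G_n=\GL_n(q)$. The cuspidal objects are the unipotent characters labelled by $d$-cores, and $\cT(w,\lambda)$ is the block with core $\lambda$ and weight $w$. Let $\beta_j\equiv j\pmod d$ be the last occupied position on runner $j$ of an abacus for $\lambda$. Then the parameters $Q_j$ are, in some order, the numbers $q^{\pm\beta_j+\kappa}$. Here $\kappa\in\bbZ$ is independent of $j$, and the sign is independent of $j$ and $\lambda$.
\end{proposition}
\begin{proof}
The action of $R^W$ shows that the unipotent characters in $\cT(w,\lambda)$ are those which occur in the thin object with all labels $\{1\}$. By Proposition \ref{p:hom} each occurs in a single degree. By Theorem \ref{t:trace} and the Murnaghan--Nakayama rule, the class of this object is the symmetric function $\pm p_d^w s_\lambda$. The description of the blocks in \cite{FS} now identifies $\cT(w,\lambda)$, and it shows that every core is cuspidal.

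Let $w=1$ and $r=r_u$, and consider the label $\{1\}$. The eigenspaces of $X$ are the $d$ characters $\nu$ obtained by replacing some $\beta_j$ by $\beta_j+d$.

We first show that each eigenvalue is a power of $q$. The character $\lambda$ occurs in $[R]\in\cT_m$, the module induced from the Borel subgroup, so it suffices to consider $X$ on $[r]$. The morphisms $(A,\mathrm{id}):[FA]\to[A]$ identify the functor induced by $F$ on $\cT_n$ with the identity. For $A=r$ this morphism is $X^{\pm1}$, and for $A=R$ it is $1$. So $X^{\pm1}$ acts on $\RHom([R],[r])$ by the map induced by $F$. This complex is filtered by the twisted Hochschild complexes of $R$ with coefficients in $\RHom(\Delta_x,r\nabla_x)$, for $x\in W$. Tensor with $K$, complete at $x_i=1$, and use the coordinates $\log x_i$. Then these complexes are completions of graded ones, and $F$ acts in degree $k$ by $q^k$. This proves the claim.

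Next we compute $X^d$. By (H4) and (T3), the full twist $\nabla_{w_0}^2$ gives an automorphism $z_n$ of the identity functor of $\cT_n$, and $X^d=(z_nz_m^{-1})^{\pm1}$. Apply the proofs of Lemma \ref{l:rel}$(b)$ and Proposition \ref{p:hom} with $\vartheta=0$. They show that the transports given by the $\nabla_s$ generate the endomorphism algebra of the unipotent characters in $[R]$, and that they satisfy the Hecke relation with parameter $q^{\pm1}$. This is compatible with Harish-Chandra induction, so the resulting labelling by partitions is the usual one up to transposition. Therefore $z_n$ acts on $\nu$ by $q^{\pm\binom n2\pm c(\nu)}$, where $c(\nu)$ is the sum of the contents. Finally, $c(\nu)-c(\lambda)-d\beta_j$ is independent of $j$.
\end{proof}

\section{Extra symmetries and comparison of blocks}\label{s:comp}

In this section we fix $(d,a,w)$ with $w>0$. We show that the integral endomorphism algebra is locally constant in the parameters, and then move the parameters close to those of a general linear group.

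\subsection{Rigidity}
\begin{definition}
A \emph{system} with parameters $(\omega,t,Q)$ is an $\cO$-linear category whose objects are the configurations of weight $w$ and whose morphism modules are free of finite rank. It is equipped with dots, transports and merges, and over $K$ with splits, such that:
\begin{itemize}
\item[(S1)] transport is functorial and moves labels along paths, according to the rule given by $\omega$; merges and splits respect labels, are transitive, commute with transport and satisfy $\sfm\sfs=1$;
\item[(S2)] the category is generated by dots, transports, merges and the morphisms $\sfs_\varphi$;
\item[(S3)] the conclusions of Proposition \ref{p:hecke} hold.
\end{itemize}
Here $t$ is a topological generator of $U$, and $Q$ has one member in each coset $\omega^jU$. The \emph{algebra} of a system is the endomorphism algebra of a sum of configurations, one for each partition of $w$.
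\end{definition}

By Sections \ref{s:tilt} and \ref{s:end}, the objects $\Pi_u\lambda$ form a system. Its algebra becomes semisimple over $K$.

\begin{proposition}\label{p:rigid}
Let $E$ be the algebra of a system with parameters $(\omega,t,Q)$, and assume that $K\otimes E$ is semisimple. Let $E_\nu$, for $\nu\ge1$, be the algebras of systems with parameters $(\omega,t_\nu,Q_\nu)$, whose morphisms are described as in Proposition \ref{p:hom}. If $t_\nu\to t$ and $Q_\nu\to Q$, then $E_\nu\cong E$ for all large $\nu$.
\end{proposition}
\begin{proof}
Choose a base point in each connected component of the space of thin labelled configurations. For every labelled configuration choose a thin refinement and a path from it to a base point. By (S3), these choices identify each labelled configuration with the image of an idempotent of $H_\eta(t,Q)$. By (S1), each component of a transport, merge or split then takes the form $e\,\beta\,e'$. The braid $\beta$ and the symmetrizers $e,e'$ depend only on the choices. The dots and the coefficients of the $\sfs_\varphi$ do not depend on the system either.

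Now regard $t$ and $Q$ as invertible indeterminates over $K$, and invert the quantum integers in $t$. The same formulas define an algebra $\mathbb E$, finite and projective over this ring, which specializes to $K\otimes E$ and to each $K\otimes E_\nu$. Every word in the generators defines an element of $\mathbb E$, which specializes to the value of that word in each system.

Proposition \ref{p:hom} provides words $b_1,\dots,b_r$ which form an $\cO$-basis of every $E_\nu$. Write an arbitrary word in this basis for each $\nu$. As $\cO$ is compact, a subsequence of the coefficient vectors converges. So in $E$ the word is also an $\cO$-linear combination of the $b_i$. By (S2) the $b_i$ span $E$, and by comparing ranks they form a basis.

The structure constants in this basis are thus rational functions which are regular at $(t,Q)$. So for every $k$ we have $E_\nu/\ell^k\cong E/\ell^k$ when $\nu$ is large. By Higman's theorem \cite{Hi}, an order in a separable $K$-algebra is determined among $\cO$-free algebras by its reduction modulo a sufficiently high power of $\ell$.
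\end{proof}

\subsection{Extra symmetries}
\begin{lemma}\label{l:scale}
Let $c\in\mu_d(\bbZ_\ell)\times U$. Multiplying the transports of a system by suitable invertible dots changes its parameters to $(\omega,t,cQ)$.
\end{lemma}
\begin{proof}
Write $c=c_0\xi^e$ with $c_0^d=1$ and $e\in\bbZ_\ell$, and put
\[g_k=c_0^k\prod_{i=1}^k\Big(\frac{x_i^\xi-1}{x_i-1}\Big)^e\in Z_k^\times.\]
The product telescopes on each nontrivial orbit. So at a multiset which contains $1$ exactly $k'$ times, $g_k$ has the value $c_0^k\xi^{ek'}$. In particular these dots are invariant under $\omega$ and multiplicative under refinement.

Choose a ray in $\bbC^\times/\mu_d$; it suffices to consider configurations which avoid it. Multiply $\tau_\gamma$ by the dot $g_k^{\pm1}$ whenever a point of multiplicity $k$ crosses the ray, the sign being that of the crossing. This preserves (S1) and (S2). Among the relations of Lemma \ref{l:rel} it affects only $(d)$, where it replaces $X$ by $cX$.
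\end{proof}

\begin{lemma}\label{l:galois}
Let $\chi\in\widehat\bbZ^\times$. The algebra of a system with parameters $(\omega,t,Q)$ is also the algebra of a system with parameters $(\omega^\chi,t^\chi,Q^\chi)$.
\end{lemma}
\begin{proof}
We use the Galois action on profinite braid groupoids, in the form given by Drinfeld \cite[\S4]{Dr}. An element of $\operatorname{Gal}(\overline\bbQ/\bbQ)$ with cyclotomic character $\chi$ gives an automorphism $\mathsf g$ of the profinite groupoids of parenthesized braids. It fixes the objects and the underlying permutations, and it commutes with the insertion of one braid into a strand of another. It raises the elementary half twist to the power $\chi$, and multiplies the associator by an element of the commutator subgroup.

Identify $\bbC^\times/\mu_d$ with $\bbC^\times$ by $z\mapsto z^d$, and regard the origin as an additional, leftmost strand. Parenthesized words then provide base points in the spaces of configurations. The automorphism groups in a system are profinite, so transport extends to profinite braids. Between base points put $\tau'_\gamma=\tau_{\mathsf g(\gamma)}$. Keep the dots, and keep the merges and splits which collapse a bracket.

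The automorphism $\mathsf g$ multiplies winding numbers about the origin by $\chi$, so $\tau'$ moves labels according to $\omega^\chi$. It commutes with insertion, so $\tau'$ commutes with merges and splits. Now extend the structure to all configurations by choosing a path from each one to a base point. To merge a refinement, carry it along that path and then move each cluster to a parenthesized position. The result does not depend on the last move, since merges absorb braids inside clusters. Splits are treated in the same way. This gives (S1).

Since $\mathsf g$ is an automorphism, the new transports span the same modules as the old ones, which gives (S2). The local monodromies of Lemma \ref{l:rel} are replaced by conjugates of their $\chi$-th powers. So they satisfy the same relations with $t^\chi$ and $Q^\chi$; note that $(-1)^\chi=-1$. Dimensions and symmetrizers are unchanged, which gives (S3).
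\end{proof}

\subsection{The proof of the main theorems}
Choose a topological generator $q_\infty$ of $\mu_d(\bbZ_\ell)\times U$. By Dirichlet's theorem there are primes $q_\nu$ converging to $q_\infty$ in $\bbZ_\ell$. For large $\nu$ the groups $\GL_n(q_\nu)$ have the invariants $d$ and $a$. Their parameter $\omega_\infty$ is constant, and their parameters $t_\nu$ converge to a topological generator $t_\infty$ of $U$.

\begin{proposition}\label{p:main}
For any factor $\cT(w,\lambda)$ with invariants $(d,a,w)$ and all large $\nu$, the category $\cT(w,\lambda)$ is equivalent to the derived category of the principal block of $\GL_{dw}(q_\nu)$.
\end{proposition}
\begin{proof}
Let $E$ be the endomorphism algebra of the tilting complex of Proposition \ref{p:tilt}. As $d$ is prime to $\ell$, there is a $\chi$ with $\omega^\chi=\omega_\infty$ and $t^\chi=t_\infty$. By Lemma \ref{l:galois}, $E$ is the algebra of a system with parameters $(\omega_\infty,t_\infty,Q)$ for some $Q$.

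The numbers $\beta_j$ of a $d$-core can be chosen independently among the large integers congruent to $j$, and the powers of $q_\nu^d$ are dense in $U$. By Proposition \ref{p:gl}, and Lemma \ref{l:scale} with $c=q_\nu^{-\kappa}$, we can therefore choose cores $\lambda_\nu$ whose systems have parameters $Q_\nu\to Q$. Rescaling by dots preserves the description of morphisms in Proposition \ref{p:hom}. So Proposition \ref{p:rigid} gives $E\cong E_\nu$ for large $\nu$.

By Rickard's theorem, $\cT(w,\lambda)$ is then the derived category of a unipotent block of weight $w$ of some $\GL_{n'}(q_\nu)$. By \cite[Theorem 7.18]{CR}, unipotent blocks of equal weight of general linear groups over the same field are derived equivalent over $\cO$.
\end{proof}

\begin{proof}[Proof of Theorem C]
The centre and the defect are derived invariants. So by Proposition \ref{p:main} each $\cT(w,\lambda)$ with $w>0$ is a single block, whose defect groups have order $\ell^{aw}(w!)_\ell$. In particular no block of defect zero lies in such a factor, so every unipotent character of defect zero is cuspidal. The theorem now follows from Proposition \ref{p:tilt}.
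\end{proof}

\begin{proof}[Proof of Theorem A and Corollary B]
Blocks of weight $0$ are matrix algebras. Two blocks with the same invariants and positive weight are both derived equivalent to the principal block of $\GL_{dw}(q_\nu)$, for large $\nu$. Corollary B is a special case. For its last statement, both principal blocks have weight $\lfloor 2n/d\rfloor$.

For the converse, we use that the order and the rank of the defect groups, and the number of simple modules, are derived invariants. For the principal block of $\GL_{dw}(q_\nu)$ these are $\ell^{aw}(w!)_\ell$, $w$, and the number of $d$-multipartitions of $w$. If $w>0$, they determine $w$, $a$ and $d$.
\end{proof}

\end{document}
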